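# Optimal Separations Against Exact Quantum Query Complexity

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct total Boolean functions whose exact quantum query complexity $Q_E$ is nearly the fourth power of their bounded-error quantum query complexity $Q$. It is also nearly the square of their zero-error randomized query complexity $R_0$. Both exponents are optimal. The best previous exponents were $2$, from the OR function, and $1.3267\ldots$, from the NAND tree.

The construction resembles the pointer functions of Ambainis, Balodis, Belovs, Lee, Santha and Smotrovs, in which a unique certificate must contain hints that only the stronger model can follow. Our hints come from an unsatisfiable system of parity equations that is hard for sum-of-squares proofs. We show that an exact quantum algorithm can be run on a pseudo-solution of this system, where the hints carry no information.

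## 1. Introduction

How much does a quantum algorithm lose if it must always stop within its query budget and always be correct? Write $D(f)$ for deterministic query complexity. Every total Boolean function $f$ satisfies

$$
Q_E(f)\le D(f)=O(Q(f)^4),\qquad Q_E(f)\le D(f)\le R_0(f)^2. \tag{1}
$$

The quartic bound is due to Aaronson, Ben-David, Kothari, Rao and Tal [ABKRT]. The quadratic bound is classical; see [BdW]. Ambainis et al. [ABB+], building on Göös, Pitassi and Watson [GPW], used pointer functions to attain both exponents for $D$. We show that both are attained even for $Q_E$.

### Previous results

The best known separations were the following. Both are listed as non-tight in the tables of [ABK, ABKRT].

* $Q_E=\Omega(Q^2)$ holds for OR, by Grover's algorithm [Gro] and the lower bound of Beals et al. [BBCMW].
* $Q_E=\Omega(R_0^{1.3267\ldots})$ holds for the balanced NAND tree, by the analysis of Saks and Wigderson [SW] and the fact that this function has full degree.

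Several neighbouring separations were obtained in 2026. They compare certificate complexity with bounded-error randomized complexity $R$ and with $Q$ [AIK, BK], $R$ with $Q$ [OAI], and $R$ with $Q_E$ [CKMPS, Ye]. In each of them the classical measure is the larger one.

The standard lower bounds on $Q_E$ are the polynomial degree and the adversary bound $\mathrm{Adv}=\Theta(Q)$. Neither can show that (1) is tight, because $\deg=O(Q^2)$ [ABKRT] and, by a recent theorem of Kothari, $\deg=O(R^{1.943})$ [Kot]. Iterating a fixed function $\varphi$ does not work either: Chiruvella et al. [CKMPS] proved that $Q_E$ then grows at rate $\max\{\deg(\varphi),\mathrm{Adv}(\varphi)\}$.

### New results

**Theorem 1.** For infinitely many $n$ there is a total Boolean function $f$ on $n^{O(1)}$ bits with

$$
Q_E(f)\ge n^2/\eta,\qquad Q(f)\le \eta\sqrt n,\qquad R_0(f)\le \eta n,\qquad \deg(f)\le\eta n,
$$

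where $\eta=\exp\big(O(\sqrt{\log n\,\log\log n})\big)=n^{o(1)}$. In particular,

$$
Q_E(f)\ge Q(f)^{4-o(1)}\qquad\text{and}\qquad Q_E(f)\ge R_0(f)^{2-o(1)} .
$$

For the second separation the loss can be made polylogarithmic.

**Theorem 2.** For infinitely many $n$ there is a total Boolean function $f$ on $n^{O(1)}$ bits with

$$
Q_E(f)=\widetilde\Omega(n^2),\qquad R_0(f)=\widetilde O(n),\qquad \deg(f)=\widetilde O(n).
$$

The effect on the separation exponents is as follows.

| Pair | Previous lower bound | This paper | Upper bound |
|---|---|---|---|
| $Q_E$ versus $Q$ | $2$ | $\mathbf 4$ | $4$ |
| $Q_E$ versus $R_0$ | $1.3267\ldots$ | $\mathbf 2$ | $2$ |
| $Q_E$ versus $R$ | $1.3267\ldots$ | $\mathbf 2$ | $2.943$ [Kot] |

Theorem 2 also shows that $Q_E$ can be nearly quadratically larger than $\max\{\deg,\mathrm{Adv}\}$ for a total function.

### The idea

A positive input of the first function in [ABB+] has a unique short certificate. The certificate is a tree of pointers, so Grover search checks it quickly. It must also contain *back pointers*. These are hints that guide a randomized algorithm to the certificate but are useless to a deterministic one. Our function has a similar design, with hints that are useless to exact quantum algorithms.

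The certificate is stored at one of polynomially many addresses, as in the cheat-sheet form of pointer functions [ABK]. Without hints, finding it takes about $n^2$ quantum queries. We add a string $z$ of $n^2$ bits and assign to each address about $n$ parity equations on $z$, drawn from a fixed system. The certificate counts only if the equations of its address hold.

* Every actual $z$ violates a constant fraction of the system. As a result, only $O(n)$ addresses pass a random spot check. A tournament then selects one of them to verify.
* There is a pseudo-expectation of degree $\Omega(n^2)$ under which all the equations hold. An exact algorithm remains correct on this pseudo-input, where the hints rule out no address.

Section 3 proves the simulation behind the second point. Sections 4–6 give a general construction, and Section 7 applies it twice.

## 2. Preliminaries

Logarithms are base 2. The measure $Q$ allows error $1/3$, and $R_0$ is worst-case expected cost. We write $C$ and $C_1$ for certificate and 1-certificate complexity.

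A quantum query multiplies a basis state with query index $i$ by $(-1)^{x_i}$, and acts trivially on a dummy index. The output is read by a measurement in the computational basis. We write the bits of $z$ as signs, so a query to $z_i$ multiplies by $z_i$. The degree of a function on $\{\pm1\}^N$ is the degree of its multilinear polynomial.

Besides Grover search, we use four published results. All their constants are absolute.

**Fact A (adversary bound [HLŠ, Rei, Kim]).** For possibly partial Boolean functions, $Q(g)=\Theta(\mathrm{Adv}(g))$ and $\mathrm{Adv}(g\circ g')\ge \mathrm{Adv}(g)\,\mathrm{Adv}(g')$.

Moreover, suppose real numbers $\mu_{x,i}$ satisfy $\sum_i\mu_{x,i}^2\le A_{g(x)}$ for every $x$ in the domain, and

$$
\sum_{i:\,x_i\ne x'_i}\mu_{x,i}\,\mu_{x',i}=1\qquad\text{whenever } g(x)\neq g(x').
$$

Then $Q(g)=O(\sqrt{A_0A_1})$.

**Fact B (strong direct product theorem [LR]).** There is $\alpha>0$ with the following property. For every possibly partial Boolean function $g$ and every $k$, a quantum algorithm that outputs $(g(x^1),\dots,g(x^k))$ with probability at least $2^{-\alpha k}$ on every tuple of inputs from the domain makes at least $\alpha k\,Q(g)$ queries.

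A *pseudo-expectation of degree $2d$* is a linear functional $\widetilde{\mathbb E}$ on the real functions of degree at most $2d$ on $\{\pm1\}^N$ such that $\widetilde{\mathbb E}[1]=1$, and $\widetilde{\mathbb E}[p^2]\ge0$ whenever $\deg p\le d$.

**Fact C (Grigoriev [Gri], Schoenebeck [Sch]).** There is $\gamma\in(0,1)$ such that the following holds for all large $N$, with $d=\lfloor\gamma N\rfloor$. There are functions $\chi_1,\dots,\chi_M$ on $\{\pm1\}^N$, each of the form $\pm z_iz_jz_l$, and a pseudo-expectation of degree $2d$ such that:

1. every $z$ satisfies at most $0.6M$ of the equations $\chi_e(z)=1$;
2. $\widetilde{\mathbb E}[\chi_e\,p]=\widetilde{\mathbb E}[p]$ for all $e$ and all $p$ of degree at most $2d-3$.

**Fact D (Belovs–Špalek [BŠ], Aaronson–Ben-David–Kothari [ABK]).** Each of the following total Boolean functions exists for infinitely many $m$:

1. a function $\mathrm{SUM}$ on $m$ bits with $C_1(\mathrm{SUM})=(\log m)^{O(1)}$ and $Q(\mathrm{SUM})=\widetilde\Omega(m)$;
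2. a function $\mathrm{BKK}$ on $m^2$ bits with $C(\mathrm{BKK})=\widetilde O(m)$ and $Q(\mathrm{BKK})=\widetilde\Omega(m^2)$.

The first is the Boolean encoding of $k$-sum with logarithmic $k$. We use only the stated bounds.

## 3. Running an exact algorithm on a pseudo-input

Fixing some input bits cannot increase $Q_E$. The next lemma shows that we may also replace them by a pseudo-expectation. The proof uses the standard Hilbert space of a positive functional. A different connection between quantum queries and sums of squares appears in [KLW].

**Lemma 3.** Let $f(\xi,z)$ be a total Boolean function, where $\xi$ is a bit string and $z\in\{\pm1\}^N$. Let $\widetilde{\mathbb E}$ be a pseudo-expectation of degree $2d$ in $z$, and suppose $T=Q_E(f)\le d$. Then each $f(\xi,\cdot)$ has degree at most $2d$. Moreover, some quantum algorithm making $T$ queries to $\xi$ accepts each $\xi$ with probability exactly $\widetilde{\mathbb E}[f(\xi,\cdot)]$.

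*Proof.* Let $P_j$ be the space of complex functions of degree at most $j$ on $\{\pm1\}^N$. Extend $\widetilde{\mathbb E}$ complex-linearly, and for $p,q\in P_d$ put

$$
\langle p,q\rangle=\widetilde{\mathbb E}[\bar p\,q].
$$

This Hermitian form is positive semidefinite, since $|p|^2=(\operatorname{Re}p)^2+(\operatorname{Im}p)^2$. Let $H$ be the quotient of $P_d$ by the null space of the form, and write $[p]$ for the class of $p$. Then $H$ is a finite-dimensional Hilbert space, and $[1]$ is a unit vector.

For $p,q\in P_{d-1}$ we have $z_ip,z_iq\in P_d$. Since $z_i^2=1$, we also have $\langle z_ip,z_iq\rangle=\langle p,q\rangle$. Thus $[p]\mapsto[z_ip]$ is a well-defined isometry from the image of $P_{d-1}$ into $H$. Extend it to a unitary $Z_i$ on $H$.

Let $\mathcal A$ be an exact $T$-query algorithm for $f$. Define $\mathcal A'$ by adding a register $H$, initially in state $[1]$, and changing the queries as follows.

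* If the query index names a bit of $\xi$, query that bit.
* If the query index names $z_i$, apply $Z_i$ to $H$.

This step consists of one query to $\xi$ and input-independent unitaries. All other operations of $\mathcal A$ are unchanged and act trivially on $H$.

Fix $\xi$. At any point after exactly $j$ queries, the state of $\mathcal A$ on $(\xi,z)$ has the form $\sum_\omega p_\omega(z)|\omega\rangle$ with $p_\omega\in P_j$. We claim that the state of $\mathcal A'$ at the same point is

$$
\sum_\omega|\omega\rangle\otimes[p_\omega].
$$

This holds initially. Input-independent unitaries and phases from $\xi$ preserve it by linearity. Before each query all $p_\omega$ lie in $P_{T-1}\subseteq P_{d-1}$, so $Z_i[p_\omega]=[z_ip_\omega]$. This proves the claim.

Now let the $p_\omega$ describe the final state. Because $\mathcal A$ is exact,

$$
\sum_{\omega\text{ accepting}}|p_\omega(z)|^2=f(\xi,z)\qquad\text{for every }z.
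$$

Hence $\deg f(\xi,\cdot)\le 2T\le 2d$. Applying $\widetilde{\mathbb E}$ to this identity shows that $\mathcal A'$ accepts with probability

$$
\sum_{\omega\text{ accepting}}\big\|[p_\omega]\big\|^2=\widetilde{\mathbb E}[f(\xi,\cdot)]. \qquad\blacksquare
$$

Exactness is essential in the last step. Two functions that are merely close at every point can have very different pseudo-expectations.

## 4. The construction

### 4.1 Refereed proof systems

We need certificates for which a contradiction can be resolved quickly, as in refereed games [FK].

**Definition.** Let $g$ be a possibly partial Boolean function with nonempty domain. A *refereed proof system* for $g$ with costs $(t,v,w)$, all at least 1, consists of two total Boolean functions $\mathrm{Ver}_0(x,\pi)$ and $\mathrm{Ver}_1(x,\pi)$. Here $\pi$ is a bit string of a fixed length. We require:

* **Completeness.** For each $x$ in the domain of $g$, some $\pi$ has $\mathrm{Ver}_{g(x)}(x,\pi)=1$.
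* **Verification.** $D(\mathrm{Ver}_\beta)\le t$ and $Q(\mathrm{Ver}_\beta)\le v$ for $\beta=0,1$.
* **Referee.** A deterministic algorithm, given arbitrary strings $x,\pi_0,\pi_1$, makes at most $w$ queries and outputs some $\beta$ with $\mathrm{Ver}_\beta(x,\pi_\beta)=0$.

Queries to proofs are counted. The referee must work even when $x$ is outside the domain of $g$.

**Theorem 4.** Suppose $g$ has a refereed proof system with costs $(t,v,w)$. For every $n$ larger than an absolute constant, there is a total Boolean function $f$ with

$$
\begin{aligned}
Q_E(f)&\ge\min\{\gamma n^2,\;Q(g)\},\\
\deg(f)&=O\big((n+t)\log n\big),\\
R_0(f)&=O\big(nw+(n+t)\log n\big),\\
Q(f)&=O\big((w\sqrt n+v)\log^4 n\big).
\end{aligned}
$$

Its input length is polynomial in $n$, the input length of $g$, and the proof length.

The rest of this section and Sections 5 and 6 prove Theorem 4. Put

$$
N=n^2,\qquad d=\lfloor\gamma n^2\rfloor,\qquad k=\lceil\alpha^{-1}\log(2n^4)\rceil=\Theta(\log n).
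$$

Fix $\chi_1,\dots,\chi_M$ and $\widetilde{\mathbb E}$ from Fact C. We take $n$ large enough that

$$
(k+1)\ln2\le0.03\,n\qquad\text{and}\qquad 3(k+1)n\le2d. \tag{2}
$$

### 4.2 The hints

Let $\mathcal T$ be the binary tree of all bit strings of length at most $k$. Its leaves $b\in\{0,1\}^k$ are called *addresses*. We write $u\preceq b$ if $u$ is a prefix of $b$, allowing equality.

Each node $u$ receives a list of equation indices $e(u,1),\dots,e(u,n)\in[M]$. Call $u$ *plausible for $z$* if $\chi_{e(u,j)}(z)=1$ for at least $0.8n$ values of $j$.

**Lemma 5.** The lists can be chosen so that every $z$ has fewer than $20n$ plausible nodes.

*Proof.* Choose all indices independently and uniformly, and fix $z$. Each chosen equation holds with probability at most $0.6$. By Hoeffding's inequality, a given node is plausible with probability at most $\exp(-2\cdot0.2^2n)=\exp(-0.08n)$. These events are independent for different nodes.

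Take a union bound over $z$ and over sets of $20n$ nodes. By (2), the failure probability is at most

$$
2^{n^2}\big(2^{k+1}\exp(-0.08n)\big)^{20n}\le 2^{n^2}\exp(-n^2)<1. \qquad\blacksquare
$$

Fix such lists. They are part of the definition of $f$, not of its input. For an address $b$, define

$$
W_b(z)=\prod_{u\preceq b}\ \prod_{j=1}^n\frac{1+\chi_{e(u,j)}(z)}2 .
$$

Thus $W_b(z)=1$ if all equations on the path to $b$ hold, and $W_b(z)=0$ otherwise.

There are $(k+1)n$ factors, each of degree 3. By (2) and Fact C(2), we can delete them one at a time without changing the pseudo-expectation. Therefore

$$
\widetilde{\mathbb E}[W_b]=1\qquad\text{for every address }b. \tag{3}
$$

### 4.3 The function

The input has three parts:

* $x=(x^1,\dots,x^k)$, consisting of $k$ arbitrary strings of the input length of $g$;
* an array $y$ with one cell for each address $b$, holding a flag bit $\mathrm{on}_b$ and proofs $\pi_{b,1},\dots,\pi_{b,k}$;
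* the hint string $z\in\{\pm1\}^N$.

Since $2^k=n^{O(1)}$, the input length is as claimed. Define

$$
V_b(x,y)=\mathrm{on}_b\wedge\bigwedge_{i=1}^k\mathrm{Ver}_{b_i}(x^i,\pi_{b,i}),
$$

$$
F(x,y)=\bigvee_bV_b(x,y),\qquad f(x,y,z)=\bigvee_b\big(V_b(x,y)\wedge W_b(z)\big).
$$

Both functions are total. The function $F$ is a cheat-sheet function in the sense of [ABK], and $f$ is our separating function.

**The tournament.** Given two distinct addresses, let $i$ be the first position where they differ. Name them $b^0,b^1$ so that $b^\beta_i=\beta$. Run the referee on $(x^i,\pi_{b^0,i},\pi_{b^1,i})$. If it outputs $\beta$, say that $b^{1-\beta}$ *beats* $b^\beta$.

For each $(x,y)$ this defines a tournament on the addresses, and one match costs at most $w$ queries. The loser $b$ of any match has $V_b=0$. Hence

$$
V_b(x,y)=1\quad\Longrightarrow\quad b\text{ beats every other address}. \tag{4}
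$$

In particular, at most one $V_b$ equals 1, so

$$
F=\sum_bV_b,\qquad f=\sum_bV_bW_b. \tag{5}
$$

It follows that $\deg(f)\le1+kt+3(k+1)n$, which is the degree bound of Theorem 4.

## 5. The lower bound

Let $T=Q_E(f)$. If $T>d$, then $T\ge\gamma n^2$ and we are done. Assume $T\le d$.

**Removing the hints.** By (3) and (5), for every $(x,y)$,

$$
\widetilde{\mathbb E}[f(x,y,\cdot)]=\sum_bV_b(x,y)\,\widetilde{\mathbb E}[W_b]=F(x,y).
$$

Lemma 3 therefore gives a $T$-query quantum algorithm $\mathcal B$ that computes $F$ exactly.

**Finding the address.** The remaining step is the cheat-sheet argument of [ABK], based on the hybrid method of [BBBV].

Let $x^1,\dots,x^k$ lie in the domain of $g$, and put $b=(g(x^1),\dots,g(x^k))$. The all-zero array has no flag set, so $F(x,0)=0$. By completeness, some array $y'$ that is zero outside cell $b$ has $F(x,y')=1$. The final states of $\mathcal B$ on these two inputs are orthogonal. In particular, $T\ge1$.

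Let $\psi_j$ be the state of $\mathcal B$ on $(x,0)$ just before query $j$. Let $\Pi_b$ project onto the query indices in cell $b$. Replace the queries to $(x,0)$ by queries to $(x,y')$ one at a time, starting with the last. Replacing query $j$ changes the final state by at most $2\|\Pi_b\psi_j\|$. Hence

$$
\sqrt2\le2\sum_{j=1}^T\|\Pi_b\psi_j\|.
$$

By Cauchy–Schwarz, $T\le n^2$, and the choice of $k$,

$$
\frac1T\sum_{j=1}^T\|\Pi_b\psi_j\|^2\ge\frac1{2T^2}\ge\frac1{2n^4}\ge2^{-\alpha k}.
$$

Now consider the following algorithm on $x$. Choose $j\in[T]$ uniformly, run $\mathcal B$ on $(x,0)$ until just before query $j$, and measure the query index. If it lies in a cell of the array, output that cell's address. Otherwise output an arbitrary address.

This algorithm uses at most $T$ queries and outputs $(g(x^1),\dots,g(x^k))$ with probability at least $2^{-\alpha k}$. Fact B gives $T\ge\alpha kQ(g)\ge Q(g)$. This proves the lower bound of Theorem 4.

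## 6. The upper bounds

### 6.1 Spot checks

Put $r=4(k+8)$, and choose a list $J$ of $r$ independent uniform elements of $[n]$.

A node $u$ *passes* if $\chi_{e(u,j)}(z)=1$ for every $j$ in $J$. Testing this takes at most $3r=O(k)$ queries. A node is *live* if all its prefixes, including itself, pass. For every $J$,

$$
W_b(z)=1\quad\Longrightarrow\quad b\text{ is live}. \tag{6}
$$

Call $J$ *good* if at most $20n$ nodes are live. A node that is not plausible passes with probability at most $0.8^r\le2^{-(k+8)}$. There are fewer than $2^{k+1}$ nodes. So, with probability at least $1-2^{-7}$, only plausible nodes pass. By Lemma 5, for every $z$,

$$
\Pr[J\text{ is good}]\ge0.99. \tag{7}
$$

### 6.2 The zero-error randomized algorithm

1. Sample $J$. Explore the live nodes from the root, testing the children of each live node found. If more than $20n$ live nodes are found, restart with a fresh $J$.
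2. If no address is live, output 0. Otherwise play matches between live addresses, discarding each loser, until one address $b$ remains.
3. Evaluate $V_bW_b$ deterministically and output its value.

The output 1 is always correct. If $f=1$, let $b^*$ be the address with $V_{b^*}W_{b^*}=1$. It is live by (6) and never loses by (4), so the algorithm outputs 1.

An attempt at step 1 tests $O(n)$ nodes and costs $O(nk)$ queries. By (7), the expected number of attempts is less than 2. Step 2 costs at most $20nw$, and step 3 costs at most $1+kt+3(k+1)n$. This proves the bound on $R_0(f)$.

### 6.3 The bounded-error quantum algorithm

The quantum algorithm cannot afford to list the live nodes. It searches them with the following form of quantum backtracking [Bel, Mon], for which we include a proof.

**Lemma 6.** For a labelling $a\in\{0,1\}^{\mathcal T}$, call a node *reachable* if all its prefixes, including itself, are labelled 1. Under the promise that at most $L\ge1$ nodes are reachable, $O(\sqrt{Lk})$ quantum queries to $a$ suffice to decide whether some leaf is reachable.

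*Proof.* For a positive input $a$, let $\mu_{a,\cdot}$ be the indicator of one root-to-leaf path labelled entirely by 1. This path has $k+1$ nodes.

For a negative input $a'$, let $\mu_{a',\cdot}$ be the indicator of the set of nodes labelled 0 whose proper prefixes are all labelled 1. Each such node is the root or a child of a reachable node, so there are at most $2L+1$ of them.

The path chosen for $a$ contains exactly one node of this set, namely its first node labelled 0 by $a'$. The labellings $a$ and $a'$ differ at that node. Thus Fact A applies with $A_1=k+1$ and $A_0=2L+1$. $\blacksquare$

**Sampling a live address.** Suppose $J$ is good. Let $\mathcal P$ be a property of addresses that can be tested with $q$ deterministic queries. Label an internal node 1 if it passes, and label a leaf 1 if it passes and has property $\mathcal P$. Label all other nodes 0.

Every reachable node is live, and a label can be computed and uncomputed with $O(k+q)$ queries. So Lemma 6 decides whether some live address has property $\mathcal P$ using

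$$
O\big(\sqrt{nk}\,(k+q)\big) \tag{8}
$$

queries. Call this a *detection call*.

With $k+1$ detection calls we can sample a uniform live address with property $\mathcal P$, or report that there is none. To do so, choose a uniformly random ordering of all $2^k$ addresses and find the first such address by binary search. Restricting $\mathcal P$ to an initial segment of the ordering costs no queries.

**The algorithm.** We use random pivots, as in quantum minimum finding [DH]. The sets $S_i$ below are represented by their membership tests and are never listed.

1. Sample $J$, and let $S_0$ be the set of live addresses.
2. For $i=1,\dots,k+7$, do the following. If $S_{i-1}$ is empty, leave the loop. Otherwise sample a uniform pivot $b^{(i)}\in S_{i-1}$ and put
$$
S_i=\{b\in S_{i-1}\setminus\{b^{(i)}\}:\ b\text{ beats }b^{(i)}\}.
$$
3. If no pivot was found, output 0. Otherwise evaluate $V_bW_b$ for the last pivot $b$, with error at most $0.01$, and output the result.

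**Correctness.** First suppose that $J$ is good and all subroutines are error-free. If the loop ends early, regard all later sets as empty.

A tournament on $s$ vertices has average in-degree $(s-1)/2$. Hence $\mathbb E|S_i|\le\frac12\mathbb E|S_{i-1}|$, and

$$
\Pr[S_{k+7}\ne\emptyset]\le2^k\cdot2^{-(k+7)}<0.01.
$$

If $f=0$, the output is 0 whichever pivots are chosen. If $f=1$, its witnessing address $b^*$ lies in $S_0$ by (6). By (4), it stays in the sets $S_i$ until it is chosen as a pivot, and the next set is then empty. So whenever $S_{k+7}$ is empty, the last pivot is $b^*$ and the output is 1.

There are $O(k^2)$ detection calls. Repeat each one $O(\log k)$ times and take the majority, so that their total error probability is at most $0.01$ when $J$ is good. Adding the errors from (7) and step 3, the algorithm errs with probability at most $0.04$.

**Cost.** The property defining $S_i$ among the live addresses involves at most $k+7$ matches, so $q=O(kw)$ in (8). Each detection call is given this fixed budget whether or not $J$ is good. Step 2 therefore costs

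$$
O\big(k^2\log k\cdot\sqrt{nk}\cdot kw\big)=O(k^4w\sqrt n).
$$

In step 3, evaluating $V_b$ costs $O(kv\log k)$ queries. Evaluating $W_b$ by Grover search for a violated equation costs $O(\sqrt{nk})$. The total is $O((w\sqrt n+v)\log^4n)$.

This completes the proof of Theorem 4. $\blacksquare$

## 7. Two refereed proof systems

### 7.1 Pointer trees and the proof of Theorem 1

Recursive composition was used in [ABK] to make certificates checkable by Grover search. Written as pointer trees, these certificates also have a fast referee.

**Lemma 7.** Let $\varphi:\{0,1\}^a\to\{0,1\}$ be total and nonconstant, and let $c$ be an integer with $C(\varphi)\le c\le a$. Let $g$ be the $h$-fold composition of $\varphi$ with itself. Then $g$ has a refereed proof system with

$$
w=O(hc\log(2a)),\qquad t=O(c^hw),\qquad v=O(c^{h/2}w),
$$

and proof length $O(c^hw)$.

*Proof.* Index the nodes of the formula for $g$ by strings over $[a]$ of length at most $h$. Its input bits are $x_\nu$ for $\nu\in[a]^h$.

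*Format.* A proof is a $c$-ary tree of depth $h$, whose nodes are strings $\tau$ over $[c]$. Each internal node stores a *record* of $c$ pairs

$$
(p_{\tau,j},\sigma_{\tau,j})\in[a]\times\{0,1\},\qquad j\in[c].
$$

Pointers are decoded by a fixed surjection $\{0,1\}^{\lceil\log a\rceil}\to[a]$, so every bit string of the right length is a proof.

Given a claimed output $\beta$, assign each proof node a position in the formula and a claimed value. With $\varepsilon$ the empty string, put

$$
\mathrm{pos}(\varepsilon)=\varepsilon,\quad \mathrm{claim}(\varepsilon)=\beta,\qquad
\mathrm{pos}(\tau j)=\mathrm{pos}(\tau)\,p_{\tau,j},\quad \mathrm{claim}(\tau j)=\sigma_{\tau,j}.
$$

An internal node $\tau$ is *correct* if its pointers are distinct and its record, read as a partial assignment, forces $\varphi$ to equal $\mathrm{claim}(\tau)$. A leaf $\tau$ is *correct* if $x_{\mathrm{pos}(\tau)}=\mathrm{claim}(\tau)$. Let $\mathrm{Ver}_\beta(x,\pi)=1$ exactly when all nodes are correct.

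*Completeness.* Start with $\beta=g(x)$ and work downwards. At each internal node $\tau$, record a certificate for the true input values of the gate $\mathrm{pos}(\tau)$, padded with true values to exactly $c$ positions. Every claim is then true, and every node is correct.

*Verification.* All nodes on one root-to-leaf path can be checked by reading $h$ records and one bit of $x$. This costs $O(hc\log(2a))$ queries. There are $c^h$ paths. Checking all of them gives the bound on $t$, and Grover search over them gives the bound on $v$.

*Referee.* Maintain one node of $\pi_0$ and one node of $\pi_1$ with the same position and opposite claims. Initially these are the two roots.

If the nodes are internal, read both records. If one node is incorrect, output the index of its proof. Otherwise the records force opposite values of $\varphi$, so they assign opposite bits to some common coordinate. Move to the two corresponding children, which preserves the invariant.

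At depth $h$, query $x$ at the common position. One of the two claims is false; output the index of its proof. In total the referee reads at most $2h$ records and one bit of $x$. $\blacksquare$

**Proof of Theorem 1.** Take $\varphi=\mathrm{BKK}$ on $a=m^2$ bits from Fact D, and put $c=\max\{m,C(\varphi)\}=\widetilde O(m)$. By Facts A and D,

$$
\mathrm{Adv}(\varphi)\ge c^2/\lambda\qquad\text{for some }1\le\lambda\le(\log m)^{O(1)}.
$$

Set $h=\lceil\log m/\log\log m\rceil$ and $n=c^h$, and let $g$ be the $h$-fold composition of $\varphi$. Fact A gives

$$
Q(g)=\Omega\big(\mathrm{Adv}(\varphi)^h\big)=\Omega(n^2/\lambda^h).
$$

Lemma 7 gives a refereed proof system with $w=m^{O(1)}$, $t=O(nw)$ and $v=O(w\sqrt n)$. The input length of $g$ is $m^{2h}\le n^2$, and the proof length is $n^{O(1)}$.

The quantities $\lambda^h$, $w$ and $\log n$ are all at most $m^{O(1)}$. Theorem 4 therefore gives all four bounds of Theorem 1 with $\eta=m^{O(1)}$. Finally, $\log n=\Theta(\log^2m/\log\log m)$, so $\log m=\Theta(\sqrt{\log n\,\log\log n})$. $\blacksquare$

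### 7.2 A polylogarithmic referee and the proof of Theorem 2

Here we do not need fast quantum verification, so we can avoid recursion. We use a promise variant of the function of [ABK].

Take $\mathrm{SUM}$ on $n$ bits from Fact D, and put $\kappa=C_1(\mathrm{SUM})=(\log n)^{O(1)}$. The input of $g$ consists of $2n$ blocks $X_{i,\sigma}\in\{0,1\}^n$, for $i\in[n]$ and $\sigma\in\{0,1\}$. We promise that for each $i$ exactly one value $\sigma=u_i$ has $\mathrm{SUM}(X_{i,\sigma})=1$. Define

$$
g(X)=\mathrm{SUM}(u_1,\dots,u_n).
$$

Thus $g=\mathrm{SUM}\circ\mathrm{sel}\circ\mathrm{SUM}$, where $\mathrm{sel}$ is the partial function with $\mathrm{sel}(1,0)=0$ and $\mathrm{sel}(0,1)=1$. Since $Q(\mathrm{sel})=1$, Facts A and D give $Q(g)=\widetilde\Omega(n^2)$.

A *list* consists of $\kappa$ pairs from $[n]\times\{0,1\}$, encoded as in Lemma 7. It is a *1-certificate* if its positions are distinct and it forces $\mathrm{SUM}=1$. There are two kinds of proofs, padded to a common length.

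* A proof of 0 consists of a string $u'\in\{0,1\}^n$ and lists $\rho_1,\dots,\rho_n$. It is accepted if $\mathrm{SUM}(u')=0$ and each $\rho_i$ is a 1-certificate satisfied by $X_{i,u'_i}$.
* A proof of 1 is a single list $\rho$. It is accepted if $\rho$ is a 1-certificate and $\mathrm{SUM}(X_{i,1-\sigma})=0$ for every $(i,\sigma)\in\rho$.

For completeness, suppose first that $g(X)=0$. Take $u'=u$ and a 1-certificate of each block $X_{i,u_i}$. If instead $g(X)=1$, take for $\rho$ a 1-certificate satisfied by $u$.

Both verifiers use $\widetilde O(n)$ deterministic queries. The first reads its proof and $\kappa$ bits from each of $n$ blocks. The second reads its proof and $\kappa$ whole blocks. So we may take $t=v=\widetilde O(n)$.

The referee works as follows on arbitrary strings. Recall that it outputs the index of a rejected proof.

1. Read $\rho$. If it is not a 1-certificate, output 1.
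2. Read $u'$ at the positions of $\rho$. If $u'$ satisfies $\rho$, then $\mathrm{SUM}(u')=1$, so output 0.
3. Otherwise take the first $(i,\sigma)\in\rho$ with $u'_i=1-\sigma$. Read $\rho_i$ and the bits of $X_{i,1-\sigma}$ to which it points. If $\rho_i$ is a 1-certificate satisfied by this block, then $\mathrm{SUM}(X_{i,1-\sigma})=1$, so output 1. Otherwise output 0.

This costs $w=O(\kappa\log n)$ queries. Theorem 4 now gives $Q_E(f)=\widetilde\Omega(n^2)$, $R_0(f)=\widetilde O(n)$ and $\deg(f)=\widetilde O(n)$. $\blacksquare$

## 8. Concluding remarks

Together with (1), Theorems 1 and 2 determine the largest possible exponents for total functions: $4$ for $Q_E$ versus $Q$, and $2$ for $Q_E$ versus $R_0$.

The construction is not explicit, since the parity system and the lists of Lemma 5 come from the probabilistic method. We do not know whether the factor $\eta$ in Theorem 1 can be made polylogarithmic. The exponent for $Q_E$ versus $R$ remains between $2$ and $2.943$.
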